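# Finite-size drift of the many-body localization transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random-field spin-1/2 Heisenberg chain of length $L$ is many-body localized, with probability tending to one, whenever the field strength satisfies $h\ge L^{\epsilon}$ for some fixed $\epsilon>0$. No assumption is made about level statistics. There is a complete set of exponentially localized conserved operators, correlations decay exponentially in every eigenstate, and the light cone is logarithmic. Any growth of the apparent critical field with $L$ is therefore slower than every power, which excludes the linear drift proposed from exact diagonalization. In an arbitrarily long chain at large $h$, a typical spin keeps its polarization for a time at least $\exp(h^N)$, for every $N$. We do not decide whether the critical field stays finite as $L\to\infty$.

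## I. Introduction

Anderson suggested that quenched disorder can keep an isolated system of interacting spins from reaching equilibrium [1]. Perturbative arguments for this many-body localization were given in Ref. [2], and numerical work at infinite temperature followed [3]. Pal and Huse [4] diagonalized the random-field Heisenberg chain for $L\le16$ and placed the transition at $h_c\cong3.5\pm1.0$. They also observed that their estimates move to larger $h$ as $L$ grows.

This drift has become the central difficulty of the subject. Larger samples gave $h_c\approx3.7$ [5], while estimates based on avalanches are about five times higher [6]. Šuntajs *et al.* [7] found their data consistent with a relaxation time exponential in $h$ and a crossover field proportional to $L$, which would leave no localized phase. Ref. [8] reviews the debate. Here we bound the drift rigorously.

## II. The model

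We study the ring of Ref. [4],

$$H=\sum_{x=1}^{L}\left[h_xZ_x+\vec S_x\cdot\vec S_{x+1}\right],\qquad Z_x=S^z_x,\tag{1}$$

with independent fields $h_x$ uniform in $[-h,h]$. The spectrum is almost surely nondegenerate, because its discriminant is a polynomial in the fields that is nonzero when they are large and rapidly increasing. The same holds for every piece of the chain.

For an eigenstate $a$, we call the list $m_x(a)=\langle a|Z_x|a\rangle$ its *profile*. We write $\bar O$ for the diagonal part of $O$ in the eigenbasis, which is its infinite-time average. The $\bar Z_x$ commute with $H$ and with each other, and their joint eigenvalues are the profiles.

**Theorem.** *For every integer $N\ge1$ there are $c,C,L_0>0$ such that, if $L\ge L_0$ and $h\ge L^{1/N}$, the following hold with probability at least $1-h^{-N}$. Here $d\ge C$, $A$ is any operator supported on an arc, $B$ is any operator supported at distance $d$ from that arc, and $\|A\|,\|B\|\le1$.*

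*(i) For all $t$, $\|[A(t),B]\|\le(1+|t|)^4h^{-cd}$.*

*(ii) Each $\bar Z_x$ is within $h^{-cd}$ in norm of an operator supported within distance $d$ of $x$. Any two profiles differ by at least $h^{-C}$ at some site. All level spacings are at least $h^{-C}e^{-8L}$.*

*(iii) In every eigenstate, $|\langle AB\rangle-\langle A\rangle\langle B\rangle|\le h^{-cd}$.*

*(iv) $\|\bar Z_x-Z_x\|\le Ch^{-1/2}$ for all $x$ outside a random set, which contains any given site with probability at most $Ch^{-1/2}$.*

One of the quantities used in Ref. [4] to locate the transition is the fraction of a spin modulation that relaxes,

$$f=1-\frac{|\langle a|\mathcal M|a\rangle|^2}{\langle a|\mathcal M^\dagger\mathcal M|a\rangle},\qquad \mathcal M=\sum_xe^{2\pi ix/L}Z_x .\tag{2}$$

Its average $[f]$ is taken over samples and over the middle third of the states with total $S^z=0$, for even $L$. In an ergodic phase $[f]\to1$.

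**Corollary 1.** *For every $\epsilon>0$, $[f]\to0$ as $L\to\infty$, uniformly in $h\ge L^\epsilon$. Hence, for each fixed $f_0>0$, the crossover field $\sup\{h:[f]\ge f_0\}$ is at most $L^{o(1)}$.*

**Corollary 2.** *For every $N$ there is a $C$ such that, for all $h,L\ge C$ and each site $x$, with probability at least $1-Ch^{-1/2}$,*

$$\|Z_x(t)-Z_x\|\le Ch^{-1/2}\quad\text{for all }|t|\le\exp(h^N).$$

Earlier rigorous work on the full spectrum is of two kinds. Imbrie [9] derived localization at all $L$ from an unproved assumption, limited level attraction. De Roeck, Hannani and Huveneers [10] have given a new proof from that assumption, and Borgnia *et al.* [11] have amended and extended Imbrie's proof. These works use random couplings as well as random fields. Ref. [11] also has unconditional results for heavy-tailed disorder, which do not cover (1).

The closest unconditional result is that of De Roeck, Giacomin, Huveneers and Prośniak [12]; see also Ref. [13]. Applied to the open version of (1) at large $h$, it gives a quasilocal diagonalization with probability at least $\exp(-h^{-c'}L)$, for one fixed $c'>0$. They deduce from it the absence of normal heat conduction. Their samples must be free of all resonances. Since resonant neighbors have density of order $1/h$, such samples cannot be typical when $L\gg h$, so their result leaves a linear drift open. The theorem above reaches every power of $h$, where a typical sample contains many resonances.

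Several of our tools are borrowed. Time averages were used as local integrals of motion in Ref. [14]. Finite-order perturbation theory around resonant spots appears in Ref. [15], energy filters in Ref. [16], and analytic bounds on small spectral quantities in Ref. [17]. The idea of assigning each small denominator its own random field comes from Refs. [9,12].

Two steps are, to our knowledge, new. The first replaces limited level attraction by a separation of profiles, which we prove (Lemmas 1 and 5). The second multiplies the length scale by a large factor $M$ while reducing the decay rate by an amount independent of $M$ (Lemma 6).

From now on we divide $H$ by $h$. The fields $\theta_x$ are then uniform in $[-1,1]$, the exchange is $\gamma=1/h$, and $L\le\gamma^{-N}$. Set

$$Q=6N,\quad q=2^Q,\quad\alpha=48q^3(3N+2),\quad\beta=2\alpha+6N+2,$$
$$\mu=1/(60Q),\qquad M=\lceil e^{1440N/\mu}\rceil .$$

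We next choose an integer $P$ large depending on $M$, then an integer $n$ large depending on all of these, and finally $L_0$ large, which makes $\gamma$ small. Constants in $O(\cdot)$ may depend on $N$ and $n$, but not on $\gamma$, $L$ or the sample. We put $r_0=10Qn$ and $\kappa=\gamma^\alpha/4$.

A *region* $I$ is an arc or the whole ring. Its Hamiltonian $H_I$ contains the fields and bonds inside it, and $O_I(t)$ and $\bar O^I$ refer to $H_I$. Distances in a region are measured along it, and $I(x,r)$ is the set of its sites within distance $r$ of $x$. We write

$$w(I)=\gamma^\beta e^{-8|I|}.$$

A *frequency* of $I$ is a difference $\omega=E_a-E_b$ of eigenvalues of $H_I$. It obeys $\partial\omega/\partial\theta_x=m_x(a)-m_x(b)$. We call it *steep at $x$* if this derivative has magnitude at least $\gamma^{\alpha+1}$.

## III. Can levels stick together?

This section contains the probability estimates. We first separate the profiles in short arcs. It is essential that the exponent $\alpha$ does not depend on the length of the arc.

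**Lemma 1.** *Let $I$ be an arc of at most $2r_0+1$ sites. Except with probability $O(\gamma^{3N})$, any two profiles of $H_I$ differ by at least $\gamma^\alpha$ at some site.*

*Proof.* Call a nonzero $\xi\in\{0,\pm1\}^I$ *resonant* if $|\xi\cdot\theta|\le\gamma^{1/2}$. Call $\theta$ regular if the resonant vectors span a space of dimension less than $Q$. Irregular $\theta$ have probability $O(\gamma^{Q/2})=O(\gamma^{3N})$.

Fix a regular $\theta$. The unperturbed levels are $\theta\cdot\sigma$ with $\sigma\in\{\pm\frac12\}^I$. An affine space of dimension below $Q$ contains at most $q$ vertices of a cube, so a window of width $\gamma^{1/2}$ contains at most $q$ levels. Cutting the spectrum at all spacings larger than $\gamma^{1/2}/q$ therefore gives groups of at most $q$ levels.

Move the fields along $\theta+sv$, where $v=(2^{-1},\dots,2^{-|I|})$, and turn on the exchange. For complex $|s|\le2\gamma^{2/3}$ the groups stay separated. The eigenvalues $E_i(s)$ of one group thus define a polynomial $\chi(E,s)=\prod_i(E-E_i(s))$ analytic in $s$. With subscripts denoting derivatives, put

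$$\Psi(s)=\prod_{i\ne j}\left[\chi_s(E_i)\chi_E(E_j)-\chi_s(E_j)\chi_E(E_i)\right].$$

This is symmetric in the roots, hence analytic. Where the roots are simple,

$$\Psi(s)=\prod_{i\ne j}\chi_E(E_i)\,\chi_E(E_j)\,(E_j'-E_i').\tag{3}$$

We need three bounds on $\Psi$.

First, for $|s|\le\gamma^{2/3}$ we have $|\chi_E(E_i)|\le1$, and Cauchy's estimate gives $|\chi_s(E_i)|\le\gamma^{-2/3}$. Hence $|\Psi|\le\gamma^{-q^2}$ there.

Second, let $s_*=i\gamma^{3/4}$. For $|s-s_*|\le\gamma^{3/4}/2$ the unperturbed levels are at least $2^{-|I|-1}\gamma^{3/4}$ apart. Each eigenvalue is therefore analytic and within $O(\gamma)$ of its own unperturbed level. Cauchy's estimate gives $E_i'(s_*)=v\cdot\sigma_i+O(\gamma^{1/4})$. Every factor in (3) then has magnitude at least $\gamma^{2q}$, so $|\Psi(s_*)|\ge\gamma^{2q^3}$.

Third, call a real $s\in[-\gamma,\gamma]$ bad if the spectrum is simple and two profiles differ by less than $\gamma^\alpha$ everywhere. Since $E_a=(\theta+sv)\cdot m(a)+O(\gamma)$, the two states belong to the same group. Since $E_a'=v\cdot m(a)$, that group has $|\Psi(s)|\le\gamma^\alpha$.

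Suppose the bad set of one group has measure above $\gamma^{3N+1}$. Choose $g=48q^3$ points in it, at least $\gamma^{3N+1}/2g$ apart, and interpolate $\Psi$ at these points. At $s_*$ the Lagrange polynomial is $O(\gamma^{\alpha-g(3N+1)})=O(\gamma^g)$. Hermite's remainder formula, integrated over $|s|=\gamma^{2/3}$, bounds the error by $O(\gamma^{g/12-q^2})=O(\gamma^{3q^3})$. This contradicts the lower bound on $|\Psi(s_*)|$.

Finally, cut each line parallel to $v$ into segments of parameter length $\gamma$. In any segment containing a regular point, the bad fraction is $O(\gamma^{3N})$. Integrating over lines proves the lemma. ∎

The next estimates hold at all lengths and need no information about localization.

**Lemma 2.** *Except with probability $O(\gamma^{2N})$, both of the following hold.*

*(a) In every region $I$, for all $x\in I$ and $a\ne b$, $|\langle a|Z_x|b\rangle|^2\le|E_a-E_b|/w(I)$.*

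*(b) Let $\omega_1,\dots,\omega_\ell$ be frequencies of regions $I_1,\dots,I_\ell$. If each $\omega_j$ is steep at a site $x_j\in I_j\setminus(I_1\cup\dots\cup I_{j-1})$, then*

$$\prod_{j=1}^{\ell}|\omega_1+\dots+\omega_j|\ \ge\ \prod_{j=1}^{\ell}w(I_j).\tag{4}$$

*Proof.* Label eigenvalues in increasing order.

(a) The sum of the lowest $j$ eigenvalues is concave in $\theta_x$, with slope in $[-j/2,j/2]$. Almost everywhere its second derivative is

$$-2\sum_{a\le j<b}\frac{|\langle a|Z_x|b\rangle|^2}{E_b-E_a}.$$

Integrate over $\theta_x$ and sum over $j$. This shows that the mean of $\sum_{a<b}|\langle a|Z_x|b\rangle|^2/(E_b-E_a)$ is at most $4^{|I|}$. Markov's inequality, summed over $I$ and $x$, gives failure probability $O(L\gamma^\beta)$.

(b) Fix the regions, sites and level indices. As a function of $\theta_x$, a frequency of $I$ ranges over an interval of length at most 2. It takes almost every value $y$ at most $4^{|I|}$ times, since each occurrence is a root of the polynomial $\det([H_I,\cdot\,]-y)$. Changing variables gives, for every real $s$,

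$$\int_{-1}^{1}\frac{d\theta_x}{2}\,\frac{\mathbf 1(\omega\text{ steep at }x)}{|s+\omega|^{1/2}}\le2\cdot4^{|I|}\gamma^{-\alpha-1}.$$

Apply this to $\theta_{x_\ell}$, then to $\theta_{x_{\ell-1}}$, and so on. At each stage the earlier frequencies do not depend on the variable being integrated. By Markov's inequality, the probability that the $\omega_j$ are steep and (4) fails is at most

$$\prod_j2\cdot4^{|I_j|}\gamma^{-\alpha-1}w(I_j)^{1/2}.$$

Sum one factor over its region, its site and its at most $4^{|I_j|}$ pairs of levels. Because $16e^{-4}<1$, the result is $O(L\gamma^{\beta/2-\alpha-1})=O(\gamma^{2N})$. The sum over $\ell$ is geometric. ∎

Call a site *active* if it lies in the support of a resonant vector confined to $n+1$ consecutive sites of the ring. This has probability $O(\gamma^{1/2})$. Within a region, link active sites at distance at most $2n$, and call the resulting clusters *spots*.

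A spot of diameter at least $5Qn$ contains $Q$ active sites with successive distances in $(2n,4n]$. Their resonant vectors have disjoint supports. The probability that such a spot exists is therefore $O(L\gamma^{Q/2})=O(\gamma^{2N})$.

We now fix a sample that has no such spot, satisfies Lemma 2, and satisfies Lemma 1 on every arc of at most $2r_0+1$ sites. These samples have probability at least $1-\gamma^N$. The rest of the proof of the theorem is deterministic.

## IV. Short distances

We say that the scale $r$ has *leak* $\varepsilon$ if, in every arc $I$ of $r$ sites,

$$\|[A_I(t),B]\|\le\varepsilon(1+|t|)\tag{5}$$

for all $t$ and all $A,B$ of norm at most one acting on the first and last site, respectively.

**Lemma 3.** *(a) The scale $r_0$ has leak $\varepsilon_0=\gamma^{n/3}$.*

*(b) Every region $\Lambda$ carries Hermitian operators $Y_x$, $x\in\Lambda$, with a common orthonormal eigenbasis. Any two basis vectors have eigenvalues differing by at least $\gamma^\alpha/2$ for some $x$. Moreover*

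$$\|Y_x-\bar Z_x^{\Lambda(x,r_0)}\|=O(\gamma^{n/2-\beta}),$$

*and $\|Y_x-Z_x\|=O(\gamma^{1/2})$ if $x$ is inactive.*

*Proof.* Write $H_\Lambda=H_0+V$, with $H_0=\sum\theta_xZ_x$. Every operator is a sum of components $O^\xi$ obeying $[Z_x,O^\xi]=\xi_xO^\xi$, so that $[H_0,O^\xi]=(\xi\cdot\theta)O^\xi$.

We build an anti-Hermitian $K=K_1+\dots+K_n$ order by order in $V$. The order-$j$ part of $e^KH_\Lambda e^{-K}$ is $[K_j,H_0]+R_j$, with $R_j$ determined by lower orders. Take

$$K_j=\sum_{|\xi\cdot\theta|>\gamma^{1/2}}\frac{R_j^\xi}{\xi\cdot\theta}.$$

By induction, $R_j$ and $K_j$ consist of $O(1)$ terms per site, each attached to an arc of at most $j$ bonds. Their norms are $O(\gamma^{(j+1)/2})$ and $O(\gamma^{j/2})$, respectively. A term is the same in every region containing its arc.

Taylor's formula now has two consequences. For a norm-one $O$ on $O(1)$ sites, $e^{\pm K}Oe^{\mp K}$ differs by $O(\gamma^{n/2})$ from its expansion through order $n$, and that expansion involves only terms within distance $n$ of $O$. We denote the expansion with the upper signs by $\tilde O$. Also, if $|\Lambda|\le2r_0+1$,

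$$e^KH_\Lambda e^{-K}=H'+O(\gamma^{n/2}),\tag{6}$$

where $H'$, defined in any region, is $H_0$ plus the terms through order $n$ that were not removed.

Each term of $H'$ commutes with $Z_x$ at every inactive site and touches at most one spot. For each spot, add up the terms touching it. These sums commute with each other and with the remaining, diagonal, terms. Evolution under $H'$ therefore enlarges a support by at most $5Qn+2n$, at all times. In an arc of $r_0$ sites, the evolved $\tilde A$ never meets $\tilde B$. Together with (6), this bounds the commutator in (5) by $O(\gamma^{n/2})(1+|t|)$ and proves (a).

An eigenbasis $|\lambda\rangle$ of $H'$ is obtained by fixing the inactive spins and choosing an eigenstate for each spot. Identical spot Hamiltonians are given identical bases. Define

$$T_x=\sum_\lambda\langle\lambda|\tilde Z_x|\lambda\rangle\,|\lambda\rangle\langle\lambda|,\qquad Y_x=e^{-K}T_xe^K .$$

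For inactive $x$ we have $T_x=Z_x+O(\gamma^{1/2})$, and likewise for $Y_x$. In general $T_x$ is determined within distance $5Qn+2n$ of $x$. Thus $Y_x$ changes by $O(\gamma^{n/2})$ when $\Lambda$ is replaced by $\Lambda(x,r_0)$.

Consider first an arc $I$ of at most $2r_0+1$ sites. By Lemma 1, every frequency between distinct states is steep somewhere. By (4) with $\ell=1$, all spacings are at least $w(I)$. By (6), the vectors $e^{-K}|\lambda\rangle$ are then within $O(\gamma^{n/2-\beta})$ of distinct eigenvectors of $H_I$. This proves the estimate on $Y_x-\bar Z_x^{\Lambda(x,r_0)}$. With Lemma 1, it also proves the separation by $\gamma^\alpha/2$ in such arcs.

Now take $\lambda\ne\lambda'$ in any region. If they differ at an inactive site, $T_x$ at that site separates them. Otherwise they differ on some spot. Let $I$ consist of the sites within distance $2n$ of that spot; it contains no other spot. The restrictions of $\lambda$ and $\lambda'$ to $I$ are separated by some $T_x$ of $I$. This $x$ lies within distance $n$ of the spot, since elsewhere $\tilde Z_x$ sees only inactive spins. For such $x$, $T_x$ is the same in $I$ and in $\Lambda$. ∎

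## V. Dynamics

We first show that a small leak survives when the arc is placed in a longer chain.

**Lemma 4.** *Suppose the scale $r$ has leak $\varepsilon$, and $\|O\|,\|O'\|\le1$.*

*(a) In an arc $\Lambda$, let $O$ and $O'$ lie on opposite sides of a sub-arc of $jr$ sites. Each may also act on the nearest end site of that sub-arc. Then*

$$\|[O_\Lambda(t),O']\|\le\left[9\varepsilon(1+|t|)^4\right]^j.$$

*(b) Let $O$ be supported on an arc $J$ in a region $\Lambda$, and let $I$ consist of the sites of $\Lambda$ within distance $r$ of $J$. Then*

$$\|O_\Lambda(t)-O_I(t)\|\le9\varepsilon(1+|t|)^4.$$

*Proof.* Take $t\ge0$; negative times are the same. Let $V_y=\gamma\vec S_y\cdot\vec S_{y+1}$. Let $O^0(s)$ be the evolution without this bond, supported on sites up to $y$. Duhamel's formula is

$$O(t)-O^0(t)=i\int_0^t[V_y,O^0(s)](t-s)\,ds,\tag{7}$$

where the outer evolution includes the bond. The integrand has norm at most $3\gamma/4$ times the largest norm of a commutator of $O^0(s)$ with a Pauli matrix at $y$.

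For $j=1$, first evolve with the sub-arc alone. Expanding $O$ and $O'$ in Pauli matrices at its ends gives the bound $9\varepsilon(1+t)$. Restore the left part of $\Lambda$ by applying the mirror image of (7) to $O'(-t)$. Then restore the right part by applying (7) to $O(t)$. Each costs a factor $1+t$, giving $9\varepsilon(1+t)^3$.

For $j>1$, apply (7) to the bond just before the last $r$ sites of the sub-arc. Then $O^0(t)$ commutes with $O'$. The norm of $[V_y,O^0(s)]$ is bounded by the case $j-1$, and its subsequent commutator with $O'$ by the cubic bound just proved. This gives (a). Applying (7) and the cubic bound to the at most two bonds leaving $I$ gives (b). ∎

Define

$$r_k=M^kr_0,\qquad u_k=\gamma^\beta e^{-8r_k},\qquad\varepsilon_{k+1}=\varepsilon_k^M\,u_k^{-90M}.\tag{8}$$

We will show that each $r_k<L$ has leak $\varepsilon_k$. Since $\varepsilon_0=\gamma^{2\mu r_0}$, the recursion gives

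$$\frac{\log(1/\varepsilon_k)}{r_k}\ge\Big(2\mu-\frac{180\beta}{r_0}\Big)\log\frac1\gamma-720k .$$

For $r_k<L$ we have $k\le N\log(1/\gamma)/\log M$, so $720k\le\frac\mu2\log(1/\gamma)$. For large $n$ and small $\gamma$ it follows that

$$\varepsilon_k\le\gamma^{\mu r_k}\le u_k^P.\tag{9}$$

At scale $k$ we write $X\lesssim X'$ for $X\le u_k^{-C_M}X'$, with $C_M$ depending only on $M$. For regions of at most $3r_{k+1}$ sites, the Hilbert-space dimension, $1/w$ and $1/\kappa$ are all $\lesssim1$. We use this symbol a fixed number of times, and choose $P$ so that every hidden factor is at most $\varepsilon_k^{-1/110}$. In particular, a quantity $\lesssim\varepsilon_k$ is negligible compared with $\kappa$.

**Lemma 5.** *Suppose $r_0,\dots,r_k<L$ have leaks $\varepsilon_0,\dots,\varepsilon_k$. In every region $\Lambda$ of at most $3r_{k+1}$ sites,*

$$\|\bar Z_x^\Lambda-\bar Z_x^{\Lambda(x,r_j)}\|\le2\gamma^{\mu r_j/11},\qquad0\le j\le k.\tag{10}$$

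*Any two profiles of $H_\Lambda$ differ by at least $\kappa$ at some site, and all level spacings are at least $w(\Lambda)$.*

*Proof.* Averaging over times in $[0,\tau]$ multiplies a matrix element of frequency $\omega$ by a factor of magnitude at most $(2/\tau|\omega|)^{1/2}$. By Lemma 2(a), this average of $Z_x$ in a region $I$ is within $2^{|I|}(2/\tau w(I))^{1/2}$ of $\bar Z_x^I$.

Compare consecutive members of the sequence $\Lambda(x,r_0)\subset\dots\subset\Lambda(x,r_k)\subset\Lambda$. When the smaller one is $\Lambda(x,r_j)$, take $\tau=\varepsilon_j^{-1/5}$ and compare the two finite-time averages by Lemma 4(b). The two $\bar Z_x$ then differ by $\lesssim\varepsilon_j^{1/10}$ at scale $j$, hence by at most $\varepsilon_j^{1/11}$. Summing with (9) gives (10).

By (10) and Lemma 3, every eigenstate $a$ satisfies

$$\|(Y_x-m_x(a))|a\rangle\|\le\gamma^{n/70}\quad\text{for all }x .$$

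Expand $a$ in the joint eigenbasis of the $Y_x$. Consider the basis vectors whose eigenvalue differs from $m_x(a)$ by more than $\gamma^\alpha/8$ for some $x$. Their total weight is at most $64L\gamma^{n/35-2\alpha}<\frac12$. By Lemma 3(b) only one basis vector can remain, and it has weight above $\frac12$.

Two orthogonal states cannot both have weight above $\frac12$ on the same vector. Their profiles therefore differ somewhere by at least $\gamma^\alpha/2-\gamma^\alpha/4=\kappa$. The spacing bound follows from (4) with $\ell=1$. ∎

Lemma 4(a) already supplies a factor $\varepsilon^M$ across $M$ blocks, but with a high power of $t$. The main step removes that power.

**Lemma 6.** *Under the hypothesis of Lemma 5, if $r_{k+1}<L$, then $r_{k+1}$ has leak $\varepsilon_{k+1}$.*

*Proof.* Drop the index $k$. Let $\Lambda$ be an arc made of $M$ blocks of $r$ sites, numbered from the left, and let $D=2^{Mr}$. By Lemma 5, a sub-arc of at most $j$ blocks has level spacings at least $u^j$.

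Let $A$ and $B$ act on the first and last site. Fix eigenstates $a,a'$ of $H_\Lambda$ and consider

$$F(t)=\langle a|[A_\Lambda(t),B]|a'\rangle=\sum_bA_{ab}B_{ba'}e^{i(E_a-E_b)t}-\sum_bB_{ab}A_{ba'}e^{i(E_b-E_{a'})t}.\tag{11}$$

Retain the terms whose coefficients have magnitude at least $\varepsilon^M$, and call their sum $F_0$. Then $|F-F_0|\le2D\varepsilon^M$.

Steps 1–3 concern the retained states $b$ of the first sum. The second sum is treated identically, after exchanging $a$ with $a'$ and taking adjoints. All test operators have norm at most one.

*Step 1. Each retained state looks like $a'$ on the left and like $a$ on the right.*

Choose a Schwartz function $\phi$ whose transform $\hat\phi(\omega)=\int\phi(t)e^{i\omega t}dt$ is supported in $(-1,1)$, with $|\hat\phi|\le\hat\phi(0)=1$. Put $\eta=u^{M+1}$. The filter

$$O\longmapsto\int\eta\,\phi(\eta t)\,e^{-i\Omega t}O_I(t)\,dt\tag{12}$$

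multiplies $O_{ij}$ by $\hat\phi((E_i-E_j-\Omega)/\eta)$. For $\Omega=0$ it produces $\bar O^I$. Its absolute moments up to order $4M$ are $\lesssim1$. Hence, for $O,O'$ separated by $j$ blocks as in Lemma 4(a), and for any eigenstates $b,b'$,

$$|O_{bb}-O_{b'b'}|\,|O'_{bb'}|=|\langle b|[\bar O,O']|b'\rangle|\lesssim\varepsilon^j.\tag{13}$$

We say that two states *agree* on a set if their expectations of every operator on that set differ by $\lesssim\varepsilon$.

For a retained $b$, define $p=p(b)\in\{1,\dots,M+1\}$ by $\varepsilon^p<|A_{ab}|\le\varepsilon^{p-1}$. Then $|B_{ba'}|\ge\varepsilon^{M-p+1}$. Use (13) with $O'=A$ and $j=p+1$, and again with $O'=B$ and $j=M-p+2$. We find that

$$b\text{ agrees with }a'\text{ on the blocks}\le p-2,\ \text{ and with }a\text{ on the blocks}\ge p+2.\tag{14}$$

*Step 2. Two retained states differ by a local transition.*

Let $b\ne b'$ be retained, with $p=p(b)\le p'=p(b')$. Let $J$ consist of blocks $p-1,\dots,p'+1$, and $I$ of blocks $p-2,\dots,p'+2$, both cut off at the ends of $\Lambda$. We claim that $E_b-E_{b'}$ is within $\eta$ of a frequency of $I$, and that this frequency is steep wherever the profiles of $b$ and $b'$ differ by at least $\kappa/3$.

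By (14), $b$ and $b'$ agree on each side of $J$ separately, so all such sites lie in $J$. If both sides are nonempty, take $O$ on the left and $O'$ on the right. Any eigenstate $b''\ne b$ has a profile differing from that of $b$ by at least $\kappa$ at some site $x$. Since $J$ has at least three blocks, a whole block separates $x$ from one of the two sides. Applying (13) to $Z_x$ gives $|O_{bb''}O'_{b''b}|\lesssim\varepsilon$. Summing over $b''$,

$$|(OO')_{bb}-O_{bb}O'_{bb}|\lesssim\varepsilon ,$$

and the same holds for $b'$.

Expanding in Pauli strings, we see that the reduced density matrices of $b$ and $b'$ on $\Lambda\setminus J$ are $\lesssim\varepsilon$ apart in trace norm. By Uhlmann's theorem [18], their fidelity is the maximum of $|W_{bb'}|$ over unitaries $W$ on $J$. So some such $W$ has $|W_{bb'}|\ge\frac12$.

Filter $W$ with $\Omega=E_b-E_{b'}$. Under the dynamics of $\Lambda$, the element $W_{bb'}$ is unchanged. By Lemma 4(b), using the dynamics of $I$ instead changes the result by $\lesssim\varepsilon$. Expand this last operator in the eigenbasis of $H_I$. There must be eigenstates $i,j$ of $H_I$ with

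$$|E_i-E_j-\Omega|<\eta,\qquad\big|\langle b|\,(|i\rangle\langle j|)\,|b'\rangle\big|\ge\frac1{4D^2}.$$

In particular, the projector $\Pi_i=|i\rangle\langle i|$ satisfies $\|\Pi_ib\|\ge1/4D^2$. For $x\in J$, (12) and Lemma 4(b) give

$$|m_x(b)-m_x(i)|\,\|\Pi_ib\|=\|\Pi_i(\bar Z_x^\Lambda-\bar Z_x^I)b\|\lesssim\varepsilon .$$

Thus $|m_x(b)-m_x(i)|\lesssim\varepsilon$, and likewise for $b'$ and $j$. This proves the claim. Since the profiles of $b$ and $b'$ differ somewhere by at least $\kappa$, we also have $i\ne j$.

*Step 3. Retained energies cannot crowd together.*

Let $\delta=u^9$. We show that each retained $b_0$ has at most $M/4$ other retained states within energy $\delta$, and that

$$\prod_{0<|E_b-E_{b_0}|\le\delta}|E_b-E_{b_0}|\ \ge\ u^{25M},\tag{15}$$

where the product runs over retained states.

If $p'-p\le3$ in Step 2, then $I$ has at most eight blocks, and $|E_b-E_{b'}|\ge u^8-\eta>2\delta$. So the states in (15), together with $b_0$, have values of $p$ at least four apart. This gives the count.

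Consider those with $p(b)>p(b_0)$, ordered by $p$. Let $y(b)$ be the last block in which the profiles of $b$ and $a$ differ by at least $\kappa/2$, or $-\infty$ if there is none. Suppose $b$ precedes $b'$. Their profiles differ by at least $\kappa$ at some site, which by (14) lies in a block $\ge p(b)-1$. Therefore

$$\max\{y(b),y(b')\}\ge p(b)-1.\tag{16}$$

Divide the states into two classes, according to whether $y(b)\ge p(b)-1$. Within either class, $y(b')\ge p(b)-1$ whenever $b$ precedes $b'$. This is immediate in the first class and follows from (16) in the second. Now split each class into its odd and even members. In each of the resulting four families,

$$y(b')\ge p(b)+3\quad\text{whenever }b\text{ precedes }b'.\tag{17}$$

Let $b_1,\dots,b_\ell$ be one family. By Step 2, $E_{b_j}-E_{b_{j-1}}$ is within $\eta$ of a frequency $\omega_j$ of an arc $I_j$ that ends at or before block $p(b_j)+2$. The frequency $\omega_1$ is steep somewhere.

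For $j\ge2$, (14) and (17) show that $b_{j-1}$ agrees with $a$ on block $y(b_j)$. Hence $\omega_j$ is steep at a site of that block. By (17), this site lies outside $I_1,\dots,I_{j-1}$. Lemma 2(b) therefore applies.

The arcs $I_j$ contain at most $M+5M/4\le3M$ blocks in total, so

$$\prod_j|\omega_1+\dots+\omega_j|\ge u^{3M}.$$

Each partial sum is within $M\eta\le u^M\le|E_{b_j}-E_{b_0}|$ of $E_{b_j}-E_{b_0}$. It is thus at most twice that difference in magnitude.

The states with $p(b)<p(b_0)$ give four more families, by reflection and with $a'$ in place of $a$. Altogether the product in (15) is at least $2^{-M}u^{24M}\ge u^{25M}$.

*Step 4. From short times to all times.*

Write $F_0(t)=\sum c_\omega e^{i\omega t}$ and $G(z)=\sum c_\omega/(z-\omega)$. Off the real axis, $G$ is a Laplace transform of $F_0(\pm t)$. Lemma 4(a) gives

$$|F_0(t)|\le\varepsilon^M\left[9^M(1+|t|)^{4M}+2D\right].$$

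With $\nu=4M+1$, it follows that

$$|G(z)|\le C_MD\,\varepsilon^M|\mathrm{Im}\,z|^{-\nu},\qquad0<|\mathrm{Im}\,z|\le1.\tag{18}$$

Let $z_0$ have distance $s\in(0,1]$ from the set of retained frequencies. We claim that

$$|G(z_0)|\le C_MD\,\varepsilon^Mu^{-87M}s^{-2}.\tag{19}$$

If $|\mathrm{Im}\,z_0|\ge\delta/4$, this follows from (18), since $\delta^{-\nu}\le u^{-37M}$.

Otherwise take the closed disk of radius $\rho=\delta/2$ about $x_0=\mathrm{Re}\,z_0$. Let $\Phi(z)=\prod(z-\omega)$, over the retained frequencies of both sums in (11) that lie in this disk. The function

$$G(z)\,\Phi(z)\left[1-(z-x_0)^2/\rho^2\right]^\nu$$

is analytic on the disk. On the boundary, $|\Phi|\le1$ and the bracket has modulus $2|\mathrm{Im}\,z|/\rho$. At $z_0$ the bracket is at least one. The maximum principle and (18) give

$$|G(z_0)\Phi(z_0)|\le C_MD\,\varepsilon^Mu^{-37M}.$$

For each of the two sums that has frequencies in the disk, let $\omega_*$ be the one nearest to $z_0$. Then $|z_0-\omega_*|\ge s$, and its other frequencies in the disk obey $|z_0-\omega|\ge|\omega-\omega_*|/2$. By (15), $|\Phi(z_0)|\ge s^2\,4^{-M}u^{50M}$. This proves (19).

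Finally, take $s=1/(1+|t|)$ and write

$$F_0(t)=\frac1{2\pi i}\oint e^{izt}G(z)\,dz .$$

The contour is the boundary of the union of the disks of radius $s$ about the retained frequencies. Its length is at most $4\pi Ds$, and $|e^{izt}|\le e$ on it. Hence

$$|F(t)|\le C_MD^2\varepsilon^Mu^{-87M}(1+|t|).$$

An operator norm is at most $D$ times the largest matrix element. Since $C_MD^3\le u^{-3M}$, we obtain (5) with leak $\varepsilon^Mu^{-90M}$. ∎

## VI. Spatial correlations and thermalization

*Proof of the theorem.* By Lemmas 3 and 6, every $r_k<L$ has leak $\varepsilon_k$. For the last such $k$ we have $L\le r_{k+1}$, so Lemma 5 applies to the whole ring. In what follows, fixed powers of $h$ are absorbed into $h^{-cd}$ by decreasing $c$ and increasing $C$.

Given $r_0<d\le L/2$, choose $k$ with $r_k<d\le r_{k+1}$. Lemma 4(b) and (9) give

$$\|[A(t),B]\|\le18\gamma^{\mu d/M}(1+|t|)^4.$$

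Restoring the original unit of time costs a factor $h^4$, which proves (i). Statement (ii) is Lemma 5, with the same $k$ in (10). Statement (iv) follows from (10) and Lemma 3(b), the exceptional sites being the active ones.

For (iii), the connected correlation in the state $a$ is $\sum_{b\ne a}A_{ab}B_{ba}$. Each $b\ne a$ has a profile differing from that of $a$ by at least $\kappa$ at some site. That site is at distance at least $d/2$ from the support of $B$, or else from that of $A$. Let $\Pi$ project on the states of the first kind. Then

$$\|\Pi B|a\rangle\|^2\le\kappa^{-2}\sum_x\|(\bar Z_x-m_x(a))B|a\rangle\|^2\le\kappa^{-2}\sum_x\|[\bar Z_x,B]\|^2,$$

where $x$ runs over sites at distance at least $d/2$ from $B$. By (ii), each commutator is exponentially small in $d\log h$, while $L\kappa^{-2}$ is bounded by a fixed power of $h$. The remaining states are treated in the same way with $A^\dagger$. The Cauchy–Schwarz inequality gives (iii). ∎

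*Proof of Corollary 1.* Take $N\ge1/\epsilon$. Let $\Delta_a=\langle\mathcal M^\dagger\mathcal M\rangle-|\langle\mathcal M\rangle|^2$ in the state $a$, so that $f=\Delta_a/(\Delta_a+|\langle\mathcal M\rangle|^2)$.

Bound $\Delta_a$ by the sum of the magnitudes of the connected $Z_xZ_y$ correlations. Using (iii) for distant pairs and (iv) for nearby pairs, we get

$$\max_a\Delta_a\le C\left(Lh^{-1/2}+\text{number of active sites}\right).$$

Fix $\zeta\in(0,1)$. By Markov's inequality, $\max_a\Delta_a\le\zeta^4L$ with probability tending to one. Every state with $|\langle\mathcal M\rangle|\ge\zeta\sqrt L$ then has $f\le\zeta^2$.

Any other state has $\langle\mathcal M^\dagger\mathcal M\rangle\le2\zeta^2L$. At least half its weight therefore lies on spin configurations with $|\mathcal M|\le2\zeta\sqrt L$. By orthonormality, the number of such eigenstates in the $S^z=0$ sector is at most twice the number of such configurations.

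For a uniformly chosen configuration in this sector, $\mathrm{Re}\,\mathcal M/\sqrt L$ tends to a centered Gaussian of variance $1/8$, by the central limit theorem for sampling without replacement [19]. The exceptional states thus form a fraction $O(\zeta)+o(1)$ of the sector, and also of its middle third. Let $L\to\infty$ and then $\zeta\to0$. ∎

*Proof of Corollary 2.* Use the theorem with $N+1$ in place of $N$. If $L\le h^{N+1}$, statement (iv) gives the bound for all times.

Otherwise take $L'=\lfloor h^{N+1}\rfloor$ sites centered on $x$ and close them into a ring. Let $\bar Z_x'$ be the conserved operator of this ring. With probability $1-O(h^{-1/2})$, it is within $O(h^{-1/2})$ of $Z_x$ and satisfies (ii).

The true Hamiltonian differs from that of the small ring by terms outside it and by three bonds at its ends. By (ii), $\|[H,\bar Z_x']\|=O(h^{-cL'/3})$. Hence

$$\|Z_x(t)-Z_x\|=O\big(h^{-1/2}+|t|\,h^{-cL'/3}\big).$$

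For large $h$ and $|t|\le\exp(h^N)$, the second term is negligible. ∎

## VII. Summary

We have shown, with no hypothesis on level statistics, that the model of Pal and Huse is localized throughout its spectrum at large $h$, on lengths up to any fixed power of $h$. The exponentially decaying correlations and frozen spin modulations that they saw numerically hold in this whole range. The crossover field of their relaxation diagnostic is at most $L^{o(1)}$. Neither a linear drift nor a spin relaxation time merely exponential in $h$ can be the asymptotic behavior.

The proof does not reach $L=\infty$ at fixed $h$. Each step of (8) lowers the decay rate by a constant, and the exponent $\alpha$ needed for resonant spots grows exponentially with $N$. The constants are far too large to say anything about $h\approx3.5$, and we have not addressed Poisson statistics or the universality class. Two possibilities remain: the crossover field stays bounded, or it is unbounded but grows more slowly than every power of $L$.
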